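\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,margin=27mm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{discussion}[theorem]{Discussion}
\numberwithin{equation}{section}
\newcommand{\bbR}{\mathbb R}
\newcommand{\bbZ}{\mathbb Z}
\newcommand{\cT}{\mathcal T}
\newcommand{\cD}{\mathcal D}
\newcommand{\Rext}{R^{\mathrm{ext}}}
\newcommand{\Lext}{\Lambda^{\mathrm{ext}}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ri}{\mathrm i}
\newcommand{\rd}{\,\mathrm d}

\title{Sharp bounds for circulant embedding\\ of locally positive definite covariances}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Circulant embedding samples a stationary Gaussian field on a grid by extending its
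covariance matrix to a positive semidefinite nested block circulant matrix. In dimension
$d\ge2$ such an extension can fail to exist, whatever its size, if the covariance is
positive definite only on a bounded set. In this paper we determine the extent of this
failure. If the covariance is valid on a cube $\ell$ times larger than the sampling
domain, then the fraction of the variance carried by the negative eigenvalues of the best
extension is, in the worst case, of order exactly $\ell^{-6}$ for $d=2$ and $\ell^{-4}$
for every $d\ge3$, uniformly in the mesh size. We deduce a criterion for exact embedding
which involves only a condition number. By duality, the theorem identifies the worst-case
convergence rate of the sum-of-squares hierarchy on the torus, and we obtain the same
sharp rates on the cube and the sphere. The general bounds previously available were of
second order. The planar case rests on a stable version of Hilbert's theorem on ternary
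quartics, proved using harmonic measure on the Riemann surface of the resolvent cubic.
\end{abstract}

\section{Introduction}\label{sec:intro}

Circulant embedding \cite{DN,WC} is a standard way of generating stationary Gaussian
fields in spatial statistics and uncertainty quantification. Consider a uniform grid with
spacing $h_0=1/m_0$ on the unit cube, and write $\rho(k)=\rho(-k)\in\bbR$ for the
covariance at lag $h_0k$, with $\rho(0)=1$. For $m\ge m_0$ put
\[
 R_m=[\rho(k-k')]_{k,k'\in\{0,\dots,m\}^d},\qquad R=R_{m_0},\qquad \ell=m/m_0 .
\]
Thus $R$ is the covariance matrix to be sampled and $R_m$ belongs to the enlarged cube
$[0,\ell]^d$. The method places $R$ inside a nested block circulant matrix $\Rext$, which
is diagonalised by FFT. The samples are exact if $\Rext$ is positive semidefinite.
Otherwise the negative eigenvalues are usually discarded, and their sum measures the
resulting error.

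Graham, Kuo, Nuyens, Scheichl and Sloan \cite{GKNSS} proved that, under mild hypotheses,
reflecting the covariance on a sufficiently large cube gives a positive definite
extension, and they estimated the required $\ell$ for Mat\'ern covariances. Smooth
periodisations are analysed in \cite{BGNS}. The algorithm reads $\rho$ only on a bounded
set, but the analysis needs $\rho$ to be positive definite on the whole space, since it
uses Bochner's theorem. If the covariance is a table estimated from data, or a model
trusted only up to some distance, what can be checked directly is that $R_m$ is positive
semidefinite. We ask how much this guarantees.

For $d=1$ it guarantees everything: each positive definite Toeplitz matrix has a positive
semidefinite circulant extension \cite{DMS}. For $d\ge2$ this is false, as was discovered
by Calder\'on and Pepinsky \cite{CP} and Rudin \cite{Ru}. The same obstruction underlies
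the extendibility problem of multidimensional spectral estimation \cite{LM}. To quantify
it, define the \emph{defect}
\begin{equation}\label{eq:defect}
 \cD(R)=\inf_{\Rext}\ \frac1s\sum_k\max\{-\Lext_k,0\},
\end{equation}
where $\Rext$ runs over all symmetric circulant extensions of $R$, of any size $s$, and
$\Lext_k$ are its eigenvalues. Our main result, Theorem~\ref{thm:main}, is that
\begin{equation}\label{eq:main}
 \sup\{\cD(R):R_m\text{ positive semidefinite}\}\ \sim\
 \begin{cases}\ell^{-6},&d=2,\\ \ell^{-4},&d\ge3,\end{cases}
\end{equation}
with constants depending only on $d$. No decay, smoothness or isotropy is assumed. The
exponents are the lowest degrees in which a nonnegative polynomial in $d$ variables can
fail to be a sum of squares \cite{Hi}. As a consequence, $R$ has an exact positive
definite embedding once $\ell$ exceeds a constant times $\kappa^{1/6}$ ($d=2$) or
$\kappa^{1/4}$ ($d\ge3$), where $\kappa$ is the condition number of $R_m$
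(Corollary~\ref{cor:exact}).

The closest earlier work concerns the dual problem: how large a constant must be added to
a nonnegative polynomial to make it a sum of squares of degree $r$? This constant is the
error of the sum-of-squares hierarchy of polynomial optimisation. On the torus it tends to
zero \cite{Dr}. On the sphere Reznick \cite{Re95} obtained $O(r^{-1})$, and Fang and Fawzi
\cite{FF} improved this to $O(r^{-2})$. Bounds of order $r^{-2}$ were then proved by
Laurent and Slot \cite{LS} on the cube and by Bach and Rudi \cite{BR} on the torus. Faster
convergence is known under nondegeneracy conditions at the minimisers \cite{BR}, but second
order is the best general bound known to us. These quantitative results come from inverting
a positive convolution operator, and such operators cannot approximate to higher than
second order. We instead average sums of squares that are adapted to the polynomial near
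each point. Theorems~\ref{thm:sos} and \ref{thm:sphere} show that the true rate on all
three sets is $r^{-6}$ in dimension two and $r^{-4}$ in every higher dimension.

Several ingredients have antecedents. The last step of our averaging argument is the kernel
inversion just mentioned. Lemma~\ref{lem:cubic} is an algebraic counterpart of the
Fefferman--Phong decomposition of nonnegative functions \cite{FP}. The lower bounds rescale
a polynomial which is not a sum of squares, as in \cite{Re05}. Ternary quartics are treated
as families of univariate quartics in \cite{PS}, and differentials with prescribed signs on
a real curve are studied in \cite{Na}.

The paper is organised as follows. In \S\ref{sec:embed} we state the embedding results and
reduce them to a local approximation lemma. That lemma is proved in \S\ref{sec:local},
apart from a theorem on monic quartics, which is the main technical step and occupies
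\S\ref{sec:quartic}. The cube and the sphere are treated in \S\ref{sec:other}.

\section{Circulant embedding}\label{sec:embed}

\begin{notation}
Throughout, $d\ge2$, and $p=6$ if $d=2$, $p=4$ if $d\ge3$. We write $A\lesssim B$ if
$A\le CB$, where $C$ depends only on $d$ unless stated otherwise, and $A\sim B$ if
$A\lesssim B\lesssim A$. A real polynomial is \emph{sos} if it is a sum of squares of real
polynomials. The real trigonometric polynomials with frequencies in $\{-n,\dots,n\}^d$ form
the space $\cT_n$, with maximum norm $\|f\|$ and mean value $\int f$. The cone
$\Sigma_n\subset\cT_n$ consists of the sums $\sum_i|q_i|^2$, where each $q_i$ has
frequencies in $\{0,\dots,n\}^d$. This cone is closed, as is the cone of sos polynomials of
bounded degree.
\end{notation}

\subsection{The extended matrix}

Associate with $\rho$ the functional $L(f)=\sum_k\rho(k)\widehat f(k)$. Then $R_m$ is
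positive semidefinite if and only if $L\ge0$ on $\Sigma_m$. A circulant extension of $R$
with period $N>2m_0$, and size $s=N^d$, is generated by an even function on
$(\bbZ/N\bbZ)^d$ which agrees with $\rho$ on $\{-m_0,\dots,m_0\}^d$. By Fourier inversion,
real numbers $\Lext_k=\Lext_{-k}$ are the eigenvalues of such an extension exactly when
\begin{equation}\label{eq:quad}
 L(f)=\frac1s\sum_{k\in(\bbZ/N\bbZ)^d}\Lext_k\,f(2\pi k/N)
 \qquad\text{for all }f\in\cT_{m_0}.
\end{equation}

\begin{proposition}\label{prop:dual}
We have $\cD(R)=\sup\{-L(f):f\in\cT_{m_0},\ 0\le f\le1\}$. For every $N\ge Cm_0$, some
extension of period $N$ attains the infimum in \eqref{eq:defect} to within
$C(1+\cD(R))(m_0/N)^2$.
\end{proposition}

\begin{proof}
Let $\|L\|$ and $\|L\|_N$ be the norms of $L$ on $\cT_{m_0}$ with respect to the maximum
over the torus and over the points $2\pi k/N$. By the Hahn--Banach theorem and
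symmetrisation, the least value of $s^{-1}\sum|\Lext_k|$ subject to \eqref{eq:quad} is
$\|L\|_N$. Since $s^{-1}\sum\Lext_k=1$, the least value in \eqref{eq:defect} for period $N$
is $(\|L\|_N-1)/2$. Taylor expansion at a maximum of $|f|$ and Bernstein's inequality give
$\|L\|\le\|L\|_N\le(1+C(m_0/N)^2)\|L\|$. Finally, $\|L\|=\sup_{0\le f\le1}L(1-2f)$.
\end{proof}

\subsection{Positive definiteness}

The following theorem is the main result of the paper.

\begin{theorem}\label{thm:main}
Let $m_0\ge4$ and $\ell=m/m_0\ge2$.
\begin{enumerate}
\item[\rm(i)] If $R_m$ is positive semidefinite, then $\cD(R)\lesssim\ell^{-p}$.
\item[\rm(ii)] There is a $\rho$ with $R_m$ positive semidefinite and
$\cD(R)\gtrsim\ell^{-p}$. Moreover, every stationary covariance on $\bbZ^d$ differs from
this $\rho$ by $\gtrsim\ell^{-p}$ at some lag in $\{-m_0,\dots,m_0\}^d$.
\end{enumerate}
\end{theorem}

We derive it from its dual form.

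\begin{theorem}\label{thm:sos}
There are $C,c>0$, depending only on $d$, such that for $m\ge2n\ge2$:
\begin{enumerate}
\item[\rm(i)] if $f\in\cT_n$ and $0\le f\le1$, then $f+C(n/m)^p\in\Sigma_m$;
\item[\rm(ii)] if $n\ge4$, there is an even $f\in\cT_n$ with $f\ge0$ and
$\sum_k|\widehat f(k)|\le1$ such that $f+c(n/m)^p\notin\Sigma_m$.
\end{enumerate}
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $n=m_0$. Part (i) follows from Theorem~\ref{thm:sos}(i) and
Proposition~\ref{prop:dual}. For (ii), choose a functional $L\ge0$ on $\Sigma_m$ with
$L(f+c\ell^{-p})<0$. Since $f$ is even, we may symmetrise $L$, so that it corresponds to a
real even $\rho$. Positivity gives $|\rho(k)|\le\rho(0)$, so we may normalise $\rho(0)=1$.
Then $L(f)<-c\ell^{-p}$, and Proposition~\ref{prop:dual} applies. A covariance $\rho'$ on
$\bbZ^d$ has $\sum\rho'(k)\widehat f(k)\ge0$, which gives the last assertion.
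\end{proof}

The upper bound in Theorem~\ref{thm:sos} is obtained by patching together the following
local approximations. The proof of the lemma is deferred to \S\ref{sec:local}.

\begin{lemma}\label{lem:local}
There is an integer $n_*$ with the following property. Let $F\ge0$ be smooth on $\bbR^d$,
with $|\partial^aF|\le1$ for every multi-index $a$. For each $x_0\in\bbR^d$ and
$0<\delta\le1$ there is an sos polynomial $\sigma$ such that
\begin{equation}\label{eq:local}
 |F(x)-\sigma(x)|\lesssim\delta^p\,(1+|x-x_0|/\delta)^{n_*},\qquad x\in\bbR^d .
\end{equation}
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:sos}(i)]
Put $r=\lfloor m/2\rfloor\ge n$, $\delta=n/m$ and $\theta_j=2\pi j/r$ for
$j\in\{0,\dots,r-1\}^d$. By Bernstein's inequality, Lemma~\ref{lem:local} applies to
$F(x)=f(x/n)$. It gives sos polynomials $\sigma_j$ with
$|f-\sigma_j|\lesssim\delta^p(1+r|\theta-\theta_j|)^{n_*}$ on $\bbR^d$.

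Fix a real Schwartz function $\psi$ with spectrum in $[-\frac12,\frac12]^d$. By Poisson
summation we can normalise it so that $\sum_{k\in\bbZ^d}\psi(x-2\pi k)^2=1$. Write
$\operatorname{Per}g=\sum_kg(\cdot+2\pi k)$, and set
\[
 f_1=\sum_j\operatorname{Per}\big[\psi(r(\cdot-\theta_j))^2\sigma_j\big].
\]
The same formula with $f$ in place of $\sigma_j$ returns $f$. Hence
$\|f-f_1\|\lesssim\delta^p$. Each bracket is a sum of squares of Schwartz functions $g$
with spectrum in $[-r/2,r/2]^d$, and by Parseval's identity
\[
 \operatorname{Per}[g^2](\theta)=\int_{[0,1]^d}
 \Big|\sum_kg(\theta+2\pi k)\,e^{-\ri\xi\cdot(\theta+2\pi k)}\Big|^2\rd\xi .
\]
The inner sum is a trigonometric polynomial whose frequencies lie in a cube of side $r$.
Thus $f_1\in\Sigma_r$.

It remains to absorb $w=f-f_1\in\cT_r$. The tensor product Fej\'er kernel $K\in\Sigma_m$
has Fourier coefficients $\prod_i(1-|k_i|/(m+1))$. The function $(1-|t|)^{-1}$ on
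$[-\frac12,\frac12]$ has a compactly supported Lipschitz extension, which is the Fourier
transform of an integrable function. Therefore $w=K*\widetilde w$ with
$\|\widetilde w\|\lesssim\|w\|\lesssim\delta^p$, and
$w+\|\widetilde w\|=K*(\widetilde w+\|\widetilde w\|)\in\Sigma_m$.
\end{proof}

Localising in frequency gives a criterion for exact embedding.

\begin{corollary}\label{cor:exact}
Suppose that $R_m$ is positive definite, with condition number $\kappa$. If
$\ell\ge C\kappa^{1/p}$, then $R$ has a positive definite circulant extension of every
sufficiently large period.
\end{corollary}

\begin{proof}
Let $\lambda_{\min},\lambda_{\max}$ be the extreme eigenvalues of $R_m$, and put
$L'=L-\lambda_{\min}\int$. Then $0\le L'\le\lambda_{\max}\int$ on $\Sigma_m$. Let
$w_j\in\Sigma_{m_0}$ be the translates of the Fej\'er kernel along the grid with $2m_0+1$
points per direction. The sums $\sum w_j$ and $\sum w_j^2$ are constant. Scale the $w_j$ so
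that $\sum w_j^2=1$; then $\sum w_j\lesssim1$ and $\int w_j\lesssim m_0^{-d}$.

Let $0\le f\in\cT_{m_0}$. Since $w_jf\ge0$, we have $\|w_jf\|\lesssim m_0^d\int w_jf$. The
functional $L'(w_j\,\cdot)$ is nonnegative on $\Sigma_{m-m_0}$. For $\ell\ge5$,
Theorem~\ref{thm:sos}(i) applied to $w_jf$ therefore gives
\[
 L'(f)=\sum_jL'(w_j^2f)\ge-C\ell^{-p}\sum_j\|w_jf\|\,L'(w_j)
 \ge-C\ell^{-p}\lambda_{\max}\int f .
\]
So $L(f)\ge\frac12\lambda_{\min}\int f$ under the stated condition. By compactness of the
unit sphere of $\cT_{m_0}$, for large $N$ we have $L(f)\ge\frac14\lambda_{\min}\int f$
whenever $f\ge0$ at the points $2\pi k/N$. Farkas' lemma and symmetrisation now give
\eqref{eq:quad} with all $\Lext_k\ge\lambda_{\min}/4$.
\end{proof}

\subsection{Sharpness}

Let $P$ be a nonnegative polynomial of degree $p$ which is not sos. We use the examples of
Motzkin and of Choi and Lam (see \cite{CL}), for $d=2$ and $d\ge3$ respectively:
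\[
 1+x_1^4x_2^2+x_1^2x_2^4-3x_1^2x_2^2,\qquad
 1+x_1^2x_2^2+x_2^2x_3^2+x_3^2x_1^2-4x_1x_2x_3 .
\]

\begin{lemma}\label{lem:lower}
For each $B$ there is a $\vartheta>0$ with the following property. No vector-valued finite
sum $Q$ of exponentials $e^{\ri\xi\cdot x}$ with $|\xi|\le\vartheta$ satisfies both
$|Q|^2\le B(1+|x|)^p$ on $\bbR^d$ and $\big||Q|^2-P\big|\le\vartheta$ on the unit ball.
\end{lemma}

\begin{proof}
Write $Q=Q*\vartheta^dV(\vartheta\,\cdot)$, where $V$ is a Schwartz function with
$\widehat V=1$ on the unit ball. For $|a|=p/2+1$ and $|x|\le1$,
\[
 |\partial^aQ(x)|\le B^{1/2}\vartheta^{p/2+1}
 \int_{\bbR^d}|\partial^aV(y)|\,(2+|y|/\vartheta)^{p/2}\rd y=O(\vartheta).
\]
Thus the Taylor polynomial $T$ of $Q$ of degree $p/2$ satisfies $|T|^2=P+O(\vartheta)$ on
the unit ball. For small $\vartheta$ this contradicts the closedness of the sos cone in
degree $p$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sos}(ii)]
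Let $k=\lfloor n/4\rfloor$ and $h=c_1k/m$, and put
\[
 f(\theta)=h^pP\big(h^{-1}\cos k\theta_1,\dots,h^{-1}\cos k\theta_d\big).
\]
Then $f\in\cT_n$ is even and nonnegative, and $\sum|\widehat f|\lesssim1$. Suppose that
$f+c_1h^p\in\Sigma_m$, and substitute $k\theta_i=hx_i-\pi/2$. We obtain
$P(h^{-1}\sin hx_1,\dots,h^{-1}\sin hx_d)+c_1=|Q(x)|^2$, where $Q$ has frequencies of
modulus at most $c_1\sqrt d$. For a small constant $c_1$ this contradicts
Lemma~\ref{lem:lower}. Dividing $f$ by a constant completes the proof.
\end{proof}

\section{Local sums of squares}\label{sec:local}

In this section we prove Lemma~\ref{lem:local}. We may take $x_0=0$.

\subsection{General dimension}

\begin{lemma}\label{lem:cubic}
If $T$ has degree at most three and $T+|x|^4\ge0$ on $\bbR^d$, then $T+C|x|^4$ is sos.
\end{lemma}

\begin{proof}
By duality it suffices to show that $L(T)\ge-CL(|x|^4)$ for each functional $L$ on quartics
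which is positive on nonzero squares and has $L(1)=1$. This follows if some probability
measure has the same moments as $L$ up to degree three, and has fourth moment
$\lesssim L(|x|^4)$.

The Cauchy--Schwarz inequality for $L$ shows that $\bar x=L(x)$ satisfies
$|\bar x|^4+L(|x-\bar x|^4)\lesssim L(|x|^4)$. In constructing the measure we may therefore
translate, dilate and rotate so that $L(x)=0$, $L(|x|^4)=1$ and
$L(xx^\top)=\operatorname{diag}(s_i^2)$, with $0<s_i\le1$. For $|a|=3$, let $s_a$ be the
least $s_i$ among the variables occurring in $x^a$. Cauchy--Schwarz gives
$|L(x^a)|\le s_a$.

On the coordinate subspace of these variables, fix finitely supported positive measures
$\omega_a^\pm$ whose moments of degrees one and three all vanish, except that
$\int x^a\rd\omega_a^\pm=\pm1$. (Take a signed measure with these moments and reflect its
negative part in the origin.) Choose the sign of $L(x^a)$, dilate the measure by $B/s_a$,
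and multiply it by $|L(x^a)|(s_a/B)^3$. Its mass, second moments and fourth moments are then
$O(B^{-3})$, $O(s_a^2/B)$ and $O(B)$.

The sum of these measures over $a$ has the required odd moments. For a large constant $B$,
its mass is at most $\frac12$ and its second moment matrix is at most
$\operatorname{diag}(s_i^2)$. Add a centred Gaussian measure carrying the remaining mass and
second moments.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:local} for $d\ge3$]
The cubic Taylor polynomial $T$ of $F$ satisfies $|F-T|\lesssim|x|^4$. By
Lemma~\ref{lem:cubic}, $\sigma=T+C|x|^4$ is sos, and $|F-\sigma|\lesssim|x|^4$.
\end{proof}

\subsection{The planar case}

For $d=2$ we write the variables as $z=(x,y)$. The following theorem takes the place of
Lemma~\ref{lem:cubic}. It is proved in \S\ref{sec:quartic}.

\begin{theorem}\label{thm:quartic}
Let $\alpha,\beta,\gamma$ be real polynomials in $y$ of degree at most six, with
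coefficients bounded by $B$. Suppose that
\begin{equation}\label{eq:q}
 q(x,y)=(x^2-\alpha(y))^2+\beta(y)x+\gamma(y)
\end{equation}
is nonnegative on $\bbR\times[-1,1]$. Then $q+C_B\,\delta^6(1+y^2/\delta^2)^{64}$ is sos
for all $0<\delta\le1$.
\end{theorem}

\begin{proof}[Proof of Lemma~\ref{lem:local} for $d=2$]
Let $\varrho=\max_{|a|\le5}|\partial^aF(0)|^{1/(6-|a|)}\le1$. Taylor's theorem gives
$F\lesssim(\varrho+|z|)^6$, so if $\varrho\le\delta$ we take $\sigma=0$. Otherwise replace
$F$ by $\varrho^{-6}F(\varrho\,\cdot)$ and $\delta$ by $\delta/\varrho$, which leaves
\eqref{eq:local} unchanged. Now $F\lesssim(1+|z|)^6$, and $F$ belongs to the compact family
of entire functions which are nonnegative on $\bbR^2$ and have $|\partial^aF(0)|\le1$ for
all $a$, with equality for some $|a|\le5$.

Each member of this family vanishes at the origin to even order, hence to order $0$, $2$ or
$4$. After a rotation, the Weierstrass preparation theorem applies to it, and to all nearby
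members, on a fixed bidisc. By compactness we obtain $F=UW$ on a bidisc of uniform size,
where $U^{\pm1}$ is holomorphic and uniformly bounded, and $W$ is monic in $x$, of degree
$0$, $2$ or $4$, with uniformly bounded holomorphic coefficients. For real $y$ the real
polynomial $W(\cdot,y)$ has all its zeros in the bidisc and does not change sign there.
Hence $W(\cdot,y)\ge0$ on $\bbR$, and $U>0$ at real points. After a fixed dilation we may
assume that the bidisc has radius at least $2$.

Let $\xi(y)$ be the mean of the roots of $W(\cdot,y)$, or $0$ if $W=1$. Then
$W(x+\xi(y),y)$ equals $1$, or $x^2+\gamma(y)$, or has the form \eqref{eq:q}, with
holomorphic $\alpha,\beta,\gamma$. Replace these three functions by their Taylor
polynomials of degree five, and add $Cy^6$. For large $C$ the resulting polynomial $q$ is
nonnegative on $\bbR\times[-1,1]$: the truncation error is $O(y^6)$ for bounded $x$, and the
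leading term dominates for large $x$. In the first two cases $q$ is sos for large $C$,
because a nonnegative univariate polynomial is sos. In the third case
Theorem~\ref{thm:quartic} applies. So
$\widetilde q=q+C\delta^6(1+y^2/\delta^2)^{64}$ is always sos.

Let $v$ and $\widetilde\xi$ be the Taylor polynomials of degree five of $U^{1/2}$ and
$\xi$, and put $\sigma=v^2\,\widetilde q(x-\widetilde\xi(y),y)$. The difference
$F-v^2q(x-\widetilde\xi(y),y)$ is $O(|z|^6)$ near the origin and has uniformly polynomial
growth. This gives \eqref{eq:local}.
\end{proof}

\section{Monic quartics}\label{sec:quartic}

We now prove Theorem~\ref{thm:quartic}. We shall use two classical facts. A nonnegative
polynomial of degree four in two variables is a sum of squares of quadratics \cite{Hi}. A
real symmetric matrix polynomial in one variable which is positive semidefinite on $\bbR$
equals $V^\top V$ for a real matrix polynomial $V$ (see \cite{CLR}).

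\subsection{The resolvent cubic}

For real $t$ and $\eps$ we have
\begin{equation}\label{eq:gram}
 q+\eps=(x^2-\alpha-t)^2+\begin{pmatrix}x&1\end{pmatrix}G(t,\eps)\begin{pmatrix}x\\1\end{pmatrix},
 \qquad
 G(t,\eps)=\begin{pmatrix}2t&\beta/2\\ \beta/2&\gamma+\eps-2\alpha t-t^2\end{pmatrix}.
\end{equation}
Every representation of $q+\eps$ as a quadratic form in $(x^2,x,1)$ is of this type. Its
matrix has corner entry $-\alpha-t$, and is positive semidefinite exactly when $G$ is. Also
$\det G(t,0)=-2H(t)$, where
\[
 H(t)=t^3+2\alpha t^2-\gamma t+\beta^2/8 .
\]

Since the sos cone is closed, we may add arbitrarily small constants to $\beta$ and
$\gamma$. We can thus assume that $q>0$ on $\bbR\times[-1,1]$ and that $\beta,\gamma$ have
no common zero in $[-1,1]$. For $y\in[-1,1]$ the positive quartic $q(\cdot,y)$ has a
positive definite representation, so $H(t)<0$ for some $t>0$. As $H(0)\ge0$, and $0$ is not
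a double root, $H$ has three distinct real roots
\begin{equation}\label{eq:roots}
 \lambda_1>\lambda_2\ge0\ge\lambda_3,\qquad\text{and}\qquad
 G(t,0)\succeq0\quad\text{for }\lambda_2\le t\le\lambda_1 .
\end{equation}
Our task is to select $t(y)$ holomorphically in this interval. We use the polynomials
\[
 J=\tfrac12\sum_{i<j}(\lambda_i-\lambda_j)^2=4\alpha^2+3\gamma,\qquad
 \Delta=\prod_{i<j}(\lambda_i-\lambda_j)^2 .
\]
They have bounded degree in $y$, and on $[-1,1]$ they are positive and satisfy
\begin{equation}\label{eq:J}
 \alpha^2+|\beta|^{4/3}+|\gamma|+\Delta^{1/3}\lesssim\max_i\lambda_i^2\lesssim J .
\end{equation}

For $r,S>0$, the \emph{rescaled} polynomial $S^{-2}q(S^{1/2}x,ry)$ again has the form
\eqref{eq:q}, with roots $S^{-1}\lambda_i(ry)$. Call $(r,S,\eps)$ \emph{admissible} if, after
this rescaling, the coefficients of $\alpha,\beta,\gamma$ are $O(1)$ and there is a
holomorphic function $t=O(1)$ on $|y|<1$ which, for real $y$, is real and satisfies
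$G(t(y),\eps)\succeq0$.

\begin{lemma}\label{lem:adm}
Theorem~\ref{thm:quartic} holds if there is an admissible triple with
\begin{equation}\label{eq:goal}
 r\ge\delta,\qquad S^2\eps\lesssim\delta^6,\qquad S^2(\delta/r)^{64}\lesssim\delta^6 .
\end{equation}
Here all constants may depend on $B$.
\end{lemma}

\begin{proof}
Work in the rescaled variables. Let $\widetilde t$ be the Taylor polynomial of $t$ of
degree $63$, plus a large constant times $y^{64}$. Then $0\le\widetilde t-t\lesssim y^{64}$
on $[-\frac12,\frac12]$, and $\widetilde t\sim y^{64}$ elsewhere on $\bbR$. It follows from
the form of $G$ that $G(\widetilde t,\eps+Cy^{64}+Cy^{128})\succeq0$ on all of $\bbR$.
Factorise this matrix and insert it in \eqref{eq:gram}. In the original variables we find
that $q+S^2\big(\eps+C(y/r)^{64}+C(y/r)^{128}\big)$ is sos.
\end{proof}

\subsection{Choice of scale}\label{subsec:scale}

Define $\eta$ by $\max_{[-\delta,\delta]}J=\delta^6\eta^{-2}$. We shall fix a large absolute
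constant $K$, and then a small $\eta_0=\eta_0(K,B)$. If $\eta\ge\eta_0$, then
$(\delta,\delta^3,C)$ is admissible with $t=1$, by \eqref{eq:J}, and \eqref{eq:goal} holds.

Suppose that $\eta<\eta_0$. Since $J\Delta$ has boundedly many zeros, we can choose $r$ with
\[
 \delta\eta^{-1/21}\le r\le K^{C}\delta\eta^{-1/21}
\]
so that $J\Delta\ne0$ for complex $y$ with $K^{-3}r\le|y|\le K^3r$. As $J$ has bounded
coefficients, $\delta^3\lesssim\eta$, so $K^3r<1$ if $\eta_0$ is small. Put $S^2=J(r)$. Since
$|J|\sim S^2$ on $|y|=r$ and $\deg J\le12$, we have, with constants depending on $K$,
\begin{equation}\label{eq:S}
 \delta^6\eta^{-2}\lesssim S^2\lesssim\delta^6\eta^{-2}(r/\delta)^{12}\lesssim\delta^6\eta^{-3},
 \qquad r^3/S\lesssim\eta^{6/7},\qquad r^7S^{-1/3}\lesssim\delta^6 .
\end{equation}
In particular the first and third conditions in \eqref{eq:goal} hold. It remains to find
$t$ and $\eps$.

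From now on we use the rescaled variables unless stated otherwise. Constants in these
variables are independent of $K$ and $B$. Factorising $J$ and $\Delta$, we see that on
$K^{-2}\le|y|\le K^2$ each is a monomial times $1+O(K^{-1})$. In particular
\[
 J=y^{2\nu}\big(1+O(K^{-1})\big),
\]
where $2\nu$ is the number of zeros of $J$ in the unit disc. This number is even because
$J(\pm1)>0$. By \eqref{eq:J}, the coefficients of $\alpha,\beta,\gamma$ are $O(1)$.

The coefficient of $y^{2\nu}$ in the original $J$ is comparable to $S^2r^{-2\nu}$, so
$S\le C_Br^\nu$. By \eqref{eq:S} this forces $\nu\le2$ when $\eta_0$ is small. If $\nu=0$,
the larger critical point $t=(J^{1/2}-2\alpha)/3$ of $H$ is holomorphic in the unit disc and
lies in $[\lambda_2,\lambda_1]$, so we take $\eps=0$. We are left with $\nu\in\{1,2\}$.

On the upper half of the annulus $K^{-3}\le|y|\le K^3$ the roots of $H$ are holomorphic, and
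they are real on both real segments. By reflection they are single-valued functions
$\tau_1,\tau_2,\tau_3$ on the annulus, numbered so that $\tau_i=\lambda_i$ for $y>0$. A
polynomial of bounded degree is controlled on a circle $|y|=\varrho$ by its values on
$[\varrho/2,\varrho]$. Hence \eqref{eq:J} gives $|\tau_i|\lesssim|y|^\nu$ for
$K^{-2}\le|y|\le K^2$, and Laurent expansion yields
\[
 \tau_i(y)=\big(\tau_i(1)+O(K^{-1})\big)y^\nu,\qquad K^{-1}\le|y|\le K .
\]
Since $J(1)=1$, at least two of the three differences $\tau_i(1)-\tau_j(1)$, $i<j$, are
$\sim1$. The third difference of roots is determined by these two and $\Delta$. Therefore,
on $K^{-1}\le|y|\le K$,
\begin{equation}\label{eq:gaps}
 \tau_1-\tau_2=a\,y^k\big(1+O(K^{-1})\big),\qquad
 \tau_2-\tau_3=b\,y^l\big(1+O(K^{-1})\big),
\end{equation}
with integers $k,l$ and $a,b>0$, $\max\{a,b\}\sim1$. Evaluation at $y=K^{\pm1}$ shows that
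\begin{equation}\label{eq:small}
 a\lesssim K^{-1}\ \text{ if }k\ne\nu,\qquad b\lesssim K^{-1}\ \text{ if }l\ne\nu .
\end{equation}
If $\nu=1$, the substitution $y\mapsto-y$ interchanges $a$ and $b$ up to $O(K^{-1})$. In that
case we may assume that $b\ge a/2$.

\subsection{Harmonic measure}

Take the normalisation of the curve $H=0$ over $|y|<K^3$, and continue each of its three
outer sheets by a copy of $\{|y|>K^{-3}\}\cup\{\infty\}$. This gives a compact, possibly
disconnected, three-sheeted covering of the $y$-sphere. Over $\bbR$ it consists of three
disjoint lines $\Gamma_1,\Gamma_2,\Gamma_3$, which continue the graphs of
$\lambda_1,\lambda_2,\lambda_3$.

On the part lying over $\operatorname{Im}y>0$, let $u$ be the bounded harmonic function
with boundary values $1$ on $\Gamma_3$ and $0$ on $\Gamma_1\cup\Gamma_2$. The holomorphic
differential $\varphi\rd y=2\ri\,\partial u$ extends by reflection over all finite $y$. On
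$\Gamma_i$, $\varphi$ is the inward normal derivative of $u$. Thus
\begin{equation}\label{eq:sign}
 \varphi\ge0\ \text{ on }\Gamma_1\cup\Gamma_2,\qquad \varphi\le0\ \text{ on }\Gamma_3 .
\end{equation}

Let $\varphi_i$ denote $\varphi$ on the outer sheet of $\tau_i$, and write
$\theta=\arg y$. If $u$ vanishes on both real half-axes of this sheet, then
$u=\sum_{n\ge1}u_n|y|^{-n}\sin n\theta$. Positivity on $|y|=K^{-3}$ and
$|\sin n\theta|\le n\sin\theta$ give $|u_n|\le nK^{-3(n-1)}u_1$. If both boundary values are
$1$, the same applies to $1-u$. If they differ, $u$ is $\theta/\pi$ or $1-\theta/\pi$ plus
such a series with $|u_n|\lesssim K^{-3n}$. Hence every $\varphi_i$ is $O(1/y)$ at infinity,
and on $|y|=1$
\begin{equation}\label{eq:phi}
 \varphi_1=A_1y^{-j_1}\big(1+O(K^{-1})\big),\qquad
 -\varphi_3=A_3y^{-j_3}\big(1+O(K^{-1})\big),\qquad 0\le A_i\lesssim1 .
\end{equation}
Here $j_i=1$ if $\tau_i$ is the lowest root on exactly one half-axis, and $j_i=2$
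otherwise.

For $n=0,1,2$, let $g_n(y)$ be the sum of $\tau^n\varphi$ over the three points above $y$,
where $\tau$ denotes the root of $H$. The trace of a holomorphic differential is
holomorphic, so $g_n$ is holomorphic on $|y|<K^3$. The function $g_0$ is entire and vanishes
at infinity, so $g_0=0$. With \eqref{eq:sign} at $y=1$, this gives $A_1\lesssim A_3$. It also
gives $g_1=(\tau_1-\tau_2)\varphi_1-(\tau_2-\tau_3)\varphi_3$. Therefore, on $|y|=1$,
\begin{equation}\label{eq:g1}
 g_1=aA_1\,y^{k-j_1}+bA_3\,y^{l-j_3}+O(A/K),\qquad A:=aA_1+bA_3 .
\end{equation}

\begin{lemma}\label{lem:select}
Suppose that each of the two monomials in \eqref{eq:g1} has either a nonpositive exponent or
a coefficient $O(AK^{-1/2})$. Then $(r,S,0)$ is admissible.
\end{lemma}

\begin{proof}
If $A=0$, then $\varphi=0$ and $u$ is locally constant. The component bordered by $\Gamma_3$
then has only one sheet, so $\lambda_3$ is holomorphic in the disc. We take
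$t=(\lambda_1+\lambda_2)/2=-\alpha-\lambda_3/2$.

Let $A>0$. The Fourier coefficients of $g_1$ with negative index vanish, and both
coefficients in \eqref{eq:g1} are nonnegative. So a monomial with negative exponent has
coefficient $O(A/K)$. Hence $g_1=A(1+O(K^{-1/2}))$ on the unit circle, and therefore in the
unit disc. The function $t=-2\alpha-g_2/g_1$ is thus holomorphic there. Since $g_0=0$,
summing over the three points above $y$ gives the identity
\[
 \sum_i\varphi_i\prod_{j\ne i}(T-\tau_j)=g_1\,(T-t)
\]
in the variable $T$. Consequently $g_1\,(\tau-t)=\varphi\,H'(\tau)$ at each simple root
$\tau$. For real $y$ we have $g_1>0$ and $H'(\lambda_1)>0>H'(\lambda_2)$, so \eqref{eq:sign}
gives $\lambda_2\le t\le\lambda_1$. On the unit circle
$|\varphi_1H'(\tau_1)|\lesssim aA_1\le A$, so $t=O(1)$. Now use \eqref{eq:roots}.
\end{proof}

\subsection{Completion of the proof}

There are three cases. In the first two we verify the hypothesis of
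Lemma~\ref{lem:select} directly.

\medskip\noindent\emph{Case 1: $b\ge a/2$.} Here $b\sim1$ and $l=\nu$. If $\nu=2$, then
$\tau_3$ is the lowest root on both half-axes, so $j_1=j_3=2$. For either value of $\nu$ we
thus have $j_1,j_3\ge\nu$, and the second exponent in \eqref{eq:g1} is nonpositive. If the
first is positive, then $k>\nu$, and $aA_1\lesssim A_3/K\lesssim A/K$ by \eqref{eq:small}.

\medskip\noindent\emph{Case 2: $b<a/2$ and $l\le2$.} Here $\nu=k=2$ and $\tau_1$ is the
highest root on both half-axes, so $k-j_1=0$. If $l=2$ then $j_3=2$, and otherwise
$l\le1\le j_3$. Both exponents are nonpositive.

\medskip\noindent\emph{Case 3: $b<a/2$ and $l\ge3$.} Again $\nu=k=j_1=2$ and $a\sim1$, and
now $b\lesssim K^{-1}$. We first show that we can afford $\eps=Cb^{7/3}$.

For this we return briefly to the original variables. Since $J(y)\le J(y)+J(-y)$ on
$[-1,1]$, Cauchy's estimates for the coefficients of degrees $0,2,4$ give
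$J(y)\lesssim S^2(1+|y|/r)^4+y^6$ there. Put $\varrho=\min\{1,S/r^2\}$. Then $\varrho\ge r$ by
\eqref{eq:S}, and $\varrho\sim S/r^2$ because $S\le C_Br^2$. On $[-\varrho,\varrho]$ we have
$J\lesssim\varrho^6$, hence $\Delta\lesssim\varrho^{18}$. The monomial which dominates
$\Delta$ on $|y|=r$ has degree $8+2l\ge14$. Therefore
\[
 S^6b^2\sim\Delta(r)\lesssim\varrho^{18}(r/\varrho)^{14}\sim S^4r^6 .
\]
So $b\lesssim r^3/S$, and $S^2b^{7/3}\lesssim r^7S^{-1/3}\lesssim\delta^6$ by \eqref{eq:S},
as \eqref{eq:goal} requires.

We go back to the rescaled variables. By \eqref{eq:roots}, $|\tau_2|+|\tau_3|\lesssim b$ on
$[\frac12,1]$. Thus $|\beta|+|\gamma|\lesssim b$ there, and hence on the disc $|y|\le2$. On
that disc $\alpha=-cy^2+O(K^{-1})$ with $c\sim1$, since $-2\alpha$ is the sum of the roots.
Taking a square root at the critical point of $\alpha$, we obtain a holomorphic coordinate
$w=c^{1/2}y+O(K^{-1})$ on $|y|\le\frac74$, real on the real axis, in which
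\[
 \alpha=\mu-w^2,\qquad \mu=O(K^{-1}).
\]
We work on $|w|\le w_0:=\frac54c^{1/2}$, which contains the image of the closed unit disc.
With $X=x^2+w^2$,
\begin{equation}\label{eq:circle}
 q=(X-\mu)^2+\gamma_0+\beta x+\gamma_1w,\qquad |\beta|+|\gamma_1|\lesssim b,
\end{equation}
where $\gamma_0$ is a constant and $\beta,\gamma_1$ are holomorphic in $w$. If $\mu>0$,
evaluation at $w=0$, $x=\pm\mu^{1/2}$ shows that $\gamma_0\ge0$. Fix a large absolute
constant $M$, before choosing $K$.

\medskip\noindent\emph{Case 3a: $\mu>0$ and $\mu^2\ge M(\gamma_0+b^{4/3})$.} Remove from
$|w|\le w_0$ the two discs $|w\mp\mu^{1/2}|\le\frac12\mu^{1/2}$. On what remains,
\[
 |\alpha|\gtrsim\mu+|w|^2,\qquad |\gamma|\lesssim M^{-3/4}|\alpha|^2,\qquad
 |\beta|^2\lesssim M^{-3/2}|\alpha|^3 .
\]
By Rouch\'e's theorem, $H$ has one root within $|\alpha|/2$ of $-2\alpha$ and two within
$|\alpha|/2$ of $0$. The first root defines an unramified sheet over this region. It is
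$\tau_1$ near $|y|=1$, whereas on the real segment $|w|<\frac12\mu^{1/2}$ it is the lowest
root. So $u=1$ on that segment of the sheet.

Compare $u$ with the harmonic measure of the segment in the upper half of
$|w|<3\mu^{1/2}$, with the two discs removed. Up to dilation this is a fixed domain, so
Hopf's lemma gives $u\gtrsim\sin\arg w$ on the semicircle $|w|=2\mu^{1/2}$. By the maximum
principle,
\[
 u\gtrsim\mu^{1/2}\big(|w|^{-1}-|w|/w_0^2\big)\sin\arg w
 \qquad\text{for }2\mu^{1/2}\le|w|\le w_0,\quad \operatorname{Im}w>0 .
\]
On this sheet $u(\ri)\sim A_1$, so $A_1\gtrsim\mu^{1/2}\ge b^{1/3}$. Consequently
$bA_3\lesssim b^{2/3}A\lesssim AK^{-2/3}$, and Lemma~\ref{lem:select} applies.

\medskip\noindent\emph{Case 3b: $\mu\le0$ or $\mu^2<M(\gamma_0+b^{4/3})$.} Write
$f\succeq0$ if $f$ is a quadratic form in $(x^2,x,1)$ whose matrix is holomorphic and $O(1)$
on $|w|\le w_0$, and is real positive semidefinite for real $w$.

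Put $c_2=1/(2M+2)$. The polynomial $(X-\mu)^2+\gamma_0+b^{4/3}-2c_2X^2$ is sos. For $\mu\le0$
this follows on expanding, since $\mu^2+\gamma_0$ is a value of $q$. For $\mu>0$ it follows
because $(X-\mu)^2+\mu^2/M-X^2/(M+1)$ is a square. Completing squares also gives
\[
 c_2X^2-b^{2/3}X+Cb^{4/3}\succeq0,\qquad b^{2/3}X+\beta x+\gamma_1w+Cb^{4/3}\succeq0 .
\]
Adding these three relations and using \eqref{eq:circle}, we obtain
\begin{equation}\label{eq:coercive}
 q+Cb^{4/3}-c_2X^2\succeq0 .
\end{equation}

Now replace $\beta$ and $\gamma$ in $q$ by their Taylor polynomials in $w$ of degrees two
and three, and add $C_1bX^2$. The result $Q$ is a polynomial of degree four in $(x,w)$. The
difference $Q-q$ is a quadratic form in $(x^2,xw,w^2)$ with holomorphic coefficients $O(b)$.
For large $C_1$ it is nonnegative when $w\in[-w_0,w_0]$, so $Q\ge0$ on this strip. Outside
the strip $Q>0$, since $\mu$ and $b$ are small. By Hilbert's theorem, $Q\succeq0$. For large
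$C_2$, each of the three terms on the right of
\[
 (1+C_2b)\,q+CC_2b^{7/3}
 =Q+\big[C_2c_2bX^2-(Q-q)\big]+C_2b\,\big[q+Cb^{4/3}-c_2X^2\big]
\]
is $\succeq0$, the last by \eqref{eq:coercive}. Hence $q+\eps\succeq0$ with
$\eps\lesssim b^{7/3}$. Reading off $t$ from the corner entry, as in \eqref{eq:gram}, shows
that $(r,S,\eps)$ is admissible.

\medskip
In every case Lemma~\ref{lem:adm} applies. This proves Theorem~\ref{thm:quartic}, and with
it Lemma~\ref{lem:local} and Theorems~\ref{thm:main} and \ref{thm:sos}. \qed

\section{The cube and the sphere}\label{sec:other}

Lemma~\ref{lem:local} does not refer to the torus, and it also settles the rate for two
other standard hierarchies. A \emph{certificate of order $r$} on the unit sphere
$\mathbb S^d\subset\bbR^{d+1}$ is a representation as the restriction of an sos polynomial
of degree at most $2r$. On $[-1,1]^d$ it is a representation
$\sum_{I\subseteq\{1,\dots,d\}}\sigma_I\prod_{i\in I}(1-x_i^2)$, with $\sigma_I$ sos and each
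term of degree at most $2r$. These are the certificates studied in \cite{FF} and \cite{LS}.
Let $\eps_r(f)$ be the infimum of those $\eps$ for which $f-\min f+\eps$ has a certificate of
order $r$.

\begin{theorem}\label{thm:sphere}
Fix $n\ge6$. On $[-1,1]^d$ and on $\mathbb S^d$, for all large $r$,
\[
 \sup\{\eps_r(f):\deg f\le n,\ 0\le f\le1\}\sim r^{-p},
\]
with constants depending on $d$ and $n$. For $d\ge4$ a single quartic $f$ has
$\eps_r(f)\sim r^{-4}$.
\end{theorem}

\begin{proof}
We may assume that $\min f=0$. On the cube, apply Theorem~\ref{thm:sos}(i) to
$f(\cos\theta_1,\dots,\cos\theta_d)$ and average over the sign changes of the $\theta_i$.
Each real square becomes the sum of the squares of its parity components. Each component is
$\prod_{i\in I}\sin\theta_i$ times a polynomial in the cosines, so we obtain a certificate
of order $O(m)$.

On the sphere, let $\Phi:\bbR^d\to\mathbb S^d$ be spherical coordinates, regular at
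$\Phi(0)=x'$. Choose a polynomial map $\Psi$ with $\Psi(x')=0$ and
$\Phi(\Psi(x))=x+O(|x-x'|^6)$ on $\mathbb S^d$. Apply Lemma~\ref{lem:local} to a fixed
dilate of the trigonometric polynomial $f\circ\Phi$, and compose with $\Psi$. This gives sos
polynomials $\sigma_{x'}$ of bounded degree with
\[
 |f(x)-\sigma_{x'}(x)|\lesssim r^{-p}(1+r|x-x'|)^{n_*},\qquad x\in\mathbb S^d .
\]
They can be taken piecewise constant in $x'$. Let $K_r(x\cdot x')$ be a fixed high even
power of the Fej\'er kernel of degree $r$ in the geodesic distance, normalised to have
integral one. It is the square of a polynomial of degree $O(r)$, and its integral against
$(1+r|x-x'|)^{n_*}$ is $O(1)$. So $f_1=\int K_r(x\cdot x')\sigma_{x'}(x)\rd x'$ is sos of
degree $O(r)$, and $w=f-f_1$ satisfies $\|w\|\lesssim r^{-p}$.

Convolution with $K_{r'}$ does not increase degrees. If $r'/r$ is a large constant,
Bernstein's inequality on great circles shows that it is within $\frac12$ of the identity on
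polynomials of degree at most $\deg w$. Hence $w=K_{r'}*\widetilde w$ with
$\|\widetilde w\|\le2\|w\|$, and $w+2\|w\|$ has a certificate of order $O(r)$. This proves
the upper bounds.

For the lower bounds take $f=h^pP(x_1/h,\dots,x_d/h)$ with $h=c_1/r$. It is uniformly bounded
and has minimum zero. Substitute $x_i=\sin\theta_i$ on the cube. On the sphere use spherical
coordinates with $x_i=\sin\theta_i\prod_{j<i}\cos\theta_j$ for $i\le d$. A certificate for
$f+c_1h^p$ becomes a sum of squares of trigonometric polynomials of degree $O(r)$. After
dilating $\theta$ by $h$, this contradicts Lemma~\ref{lem:lower} if $c_1$ is small. For
$d\ge4$ we can take $P$ to be the homogenised Choi--Lam quartic, and then $f=P$ does not
depend on $r$.
\end{proof}

\begin{discussion}
Theorem~\ref{thm:main} concerns the best circulant extension, and says nothing about the
particular extension by reflection used in \cite{GKNSS}. By Proposition~\ref{prop:dual}, a
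period $N\sim m_0\ell^{p/2}$ is enough to reach the order $\ell^{-p}$, and the best extension
of a given period solves a linear program. By part (ii) of the theorem, no method whose
output is the restriction of a stationary field on $\bbZ^d$ can improve this order for all
locally valid covariances.

Two questions remain. We have not tracked the dependence of the constants on $d$, so our
bounds do not supersede those of \cite{FF} when $r$ is comparable to $d$. Also, although the
exponents in \eqref{eq:main} are sharp, we do not claim that the power of $\kappa$ in
Corollary~\ref{cor:exact} is optimal.
\end{discussion}

\begin{thebibliography}{99}\small

\bibitem{BR} F. Bach and A. Rudi, Exponential convergence of sum-of-squares hierarchies for
trigonometric polynomials, \emph{SIAM J. Optim.} 33 (2023).

\bibitem{BGNS} M. Bachmayr, I. G. Graham, V. K. Nguyen and R. Scheichl, Unified analysis of
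periodization-based sampling methods for Mat\'ern covariances, \emph{SIAM J. Numer. Anal.}
58 (2020).

\bibitem{CP} A. Calder\'on and R. Pepinsky, On the phases of Fourier coefficients for
positive real periodic functions, in \emph{Computing Methods and the Phase Problem in X-Ray
Crystal Analysis}, Pennsylvania State College, 1952.

\bibitem{CL} M.-D. Choi and T.-Y. Lam, Extremal positive semidefinite forms,
\emph{Math. Ann.} 231 (1977).

\bibitem{CLR} M.-D. Choi, T.-Y. Lam and B. Reznick, Real zeros of positive semidefinite
forms I, \emph{Math. Z.} 171 (1980).

\bibitem{DMS} A. Dembo, C. L. Mallows and L. A. Shepp, Embedding nonnegative definite
Toeplitz matrices in nonnegative definite circulant matrices, with application to covariance
estimation, \emph{IEEE Trans. Inform. Theory} 35 (1989).

\bibitem{DN} C. R. Dietrich and G. N. Newsam, Fast and exact simulation of stationary
Gaussian processes through circulant embedding of the covariance matrix,
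\emph{SIAM J. Sci. Comput.} 18 (1997).

\bibitem{Dr} M. A. Dritschel, On factorization of trigonometric polynomials,
\emph{Integral Equations Operator Theory} 49 (2004).

\bibitem{FF} K. Fang and H. Fawzi, The sum-of-squares hierarchy on the sphere and
applications in quantum information theory, \emph{Math. Program.} 190 (2021).

\bibitem{FP} C. Fefferman and D. H. Phong, On positivity of pseudo-differential operators,
\emph{Proc. Natl. Acad. Sci. USA} 75 (1978).

\bibitem{GKNSS} I. G. Graham, F. Y. Kuo, D. Nuyens, R. Scheichl and I. H. Sloan, Analysis of
circulant embedding methods for sampling stationary random fields,
\emph{SIAM J. Numer. Anal.} 56 (2018); arXiv:1710.00751.

\bibitem{Hi} D. Hilbert, \"Uber die Darstellung definiter Formen als Summe von
Formenquadraten, \emph{Math. Ann.} 32 (1888).

\bibitem{LM} S. W. Lang and J. H. McClellan, Spectral estimation for sensor arrays,
\emph{IEEE Trans. Acoust. Speech Signal Process.} 31 (1983).

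\bibitem{LS} M. Laurent and L. Slot, An effective version of Schm\"udgen's
Positivstellensatz for the hypercube, \emph{Optim. Lett.} 17 (2023).

\bibitem{Na} S. M. Natanzon, \emph{Moduli of Riemann Surfaces, Real Algebraic Curves, and
Their Superanalogs}, American Mathematical Society, 2004.

\bibitem{PS} A. Pfister and C. Scheiderer, An elementary proof of Hilbert's theorem on
ternary quartics, \emph{J. Algebra} 371 (2012).

\bibitem{Re95} B. Reznick, Uniform denominators in Hilbert's seventeenth problem,
\emph{Math. Z.} 220 (1995).

\bibitem{Re05} B. Reznick, On the absence of uniform denominators in Hilbert's 17th problem,
\emph{Proc. Amer. Math. Soc.} 133 (2005).

\bibitem{Ru} W. Rudin, The extension problem for positive-definite functions,
\emph{Illinois J. Math.} 7 (1963).

\bibitem{WC} A. T. A. Wood and G. Chan, Simulation of stationary Gaussian processes in
$[0,1]^d$, \emph{J. Comput. Graph. Statist.} 3 (1994).

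\end{thebibliography}

\end{document}
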